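# THE INVARIANT MEASURES OF THE CONTACT PROCESS ON A HOMOGENEOUS TREE

Claude

*Autonomous unpublished manuscript*

We determine all invariant measures of the contact process on a homogeneous tree in the weak survival phase, including the upper critical point. The extremal ones are obtained by feeding the process from the boundary of the tree according to a countable sum of measures of finite energy. Two such boundary measures give the same invariant measure exactly when they agree on quasi-open sets. Every invariant measure is a unique mixture of extremal ones.

**1. Introduction and results.** Let $\mathbb T$ be the homogeneous tree in which every site has $d+1$ neighbors, $d\ge2$. The contact process $\zeta_t$ of Harris [5] is the Markov process on subsets of $\mathbb T$ in which an occupied site becomes vacant at rate 1, and a vacant site becomes occupied at rate $\lambda$ times its number of occupied neighbors. We write $\zeta^\eta_t$ for the process started from $\eta\subset\mathbb T$. The basic problem of its ergodic theory is to find the set $\mathcal I$ of invariant probability measures and the set $\mathcal I_e$ of extreme points of $\mathcal I$.

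Fix a root $o$ and put
$$\lambda_*=\inf\{\lambda:P(\zeta^o_t\ne\varnothing\ \forall t)>0\},\qquad \lambda^*=\inf\{\lambda:P(o\in\zeta^o_t\text{ for arbitrarily large }t)>0\}.$$
By work of Pemantle [17], Liggett [11] and Stacey [19], $\lambda_*<\lambda^*$. Outside the interval $(\lambda_*,\lambda^*]$ the problem was solved long ago. For $\lambda\le\lambda_*$ the only invariant measure is $\delta_\varnothing$. For $\lambda>\lambda^*$, the complete convergence theorem of Zhang [20] gives $\mathcal I_e=\{\delta_\varnothing,\bar\nu\}$, where $\bar\nu$ is the limit law of $\zeta_t^{\mathbb T}$.

Inside the interval there are many more. Durrett and Schinazi [3] found infinitely many extremal invariant measures. Liggett [12] gave further constructions, and Lalley [8] confirmed Liggett's conjecture that there is a spherically symmetric invariant measure whose density decays exponentially. Surveys can be found in Section I.4 of [13] and in [15]. Cox and Schinazi [1] showed that two competing types with unequal birth rates can coexist in equilibrium when both rates lie in this interval. To our knowledge, no description of $\mathcal I$ has been available for any $\lambda$ in the interval. We give one here for all of them, and assume from now on that
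$$\lambda_*<\lambda\le\lambda^*.$$

The letters $A,B$ always denote finite subsets of $\mathbb T$. A probability measure $\nu$ on subsets of $\mathbb T$ is determined by the function $q_\nu(A)=\nu(\eta:\eta\cap A=\varnothing)$. Let $m(A,B)$ be the probability that independent contact processes started from $A$ and $B$ ever occupy the same site at the same time. Our first result says that extremality is a decay of correlations.

THEOREM 1. (i) *A measure $\nu\in\mathcal I$ is extremal if and only if*
$$|q_\nu(A\cup B)-q_\nu(A)q_\nu(B)|\le m(A,B)\qquad\text{for all }A,B.\tag{1.1}$$

(ii) *The set $\mathcal I_e$ is compact, and each $\nu\in\mathcal I$ equals $\int\nu'\,\pi(d\nu')$ for a unique probability measure $\pi$ on $\mathcal I_e$.*

(iii) *If $\eta$ is nonrandom and $\zeta^\eta_t$ converges in law, then the limit is in $\mathcal I_e$.*

To list the members of $\mathcal I_e$ we need more notation. Let $|x-y|$ be the graph distance and $|x|=|x-o|$. Define the occupation time and the Green function by
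$$L^A(z)=\int_0^\infty1\{z\in\zeta^A_t\}\,dt,\qquad G(A,z)=EL^A(z).$$
For $|x-z|=n$ put $g(n)=G(x,z)$ and $u(n)=P(L^x(z)>0)$. The sequence $u$ is supermultiplicative, so $\beta=\lim u(n)^{1/n}$ exists. By a theorem of Lalley and Sellke [9] (see Theorem I.4.65 of [13]), for $\lambda\le\lambda^*$ we have
$$u(n)\le\beta^n\le d^{-n/2}.\tag{1.2}$$
This is the only deep fact about the contact process that we use.

The sector $S(y)$ consists of the sites whose path to $o$ contains $y$. The boundary $\partial\mathbb T$ is the compact space of rays $\gamma=(\gamma_0=o,\gamma_1,\dots)$, and $[y]$ is the set of rays through $y$. For a Borel measure $\mu$ on $\partial\mathbb T$ write $\mu(y)=\mu([y])$ and $\|\mu\|=\mu(\partial\mathbb T)$. The *energy* of $\mu$ is
$$I(\mu)=\iint\beta^{-|\gamma\wedge\gamma'|}\,\mu(d\gamma)\,\mu(d\gamma'),$$
where $|\gamma\wedge\gamma'|$ is the number of edges shared by the two rays. Let $\mathcal M$ be the class of countable sums of measures of finite energy. Members of $\mathcal M$ need not be $\sigma$-finite. For a finite measure $\mu$ and a trajectory $w=(w_t)$ of finite sets, put
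$$Z_{\mu,n}(w)=\sum_{|z|=n}\frac{\mu(z)}{g(n)}\int1\{z\in w_t\}\,dt.\tag{1.3}$$
The following is our main result.

THEOREM 2. (i) *If $I(\mu)<\infty$, then $Z_{\mu,n}(\zeta^A)$ converges in probability to a limit $Z_\mu(\zeta^A)$. If $\mu=\sum_k\mu_k$ with each $I(\mu_k)<\infty$, then $Z_\mu=\sum_kZ_{\mu_k}$ depends only on $\mu$.*

(ii) *For every $\mu\in\mathcal M$ there is a probability measure $\nu_\mu$ such that*
$$\nu_\mu(\eta:\eta\cap A=\varnothing)=E\exp(-Z_\mu(\zeta^A))\qquad\text{for all }A.\tag{1.4}$$

(iii) $\mathcal I_e=\{\nu_\mu:\mu\in\mathcal M\}$.

These measures have a simple meaning. Add spontaneous births at rate $\mu(z)/g(n)$ at each site $z$ with $|z|=n$, and run the process to equilibrium from the empty set. By duality, $A$ is then vacant with probability $E\exp(-Z_{\mu,n}(\zeta^A))$. So if $I(\mu)<\infty$, then $\nu_\mu$ is the limit of these equilibria as the sources recede to the boundary. The theorem says that the extremal invariant measures are such limits and their increasing limits.

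Different infinite measures can give the same $\nu_\mu$. For an open set $O\subset\partial\mathbb T$, let $\operatorname{Cap}(O)$ be the supremum of $1/I(\theta)$ over probability measures $\theta$ with $\theta(O)=1$, and let $\operatorname{Cap}(\varnothing)=0$. A Borel set $U$ is *quasi-open* if there are open sets $O$ of arbitrarily small capacity for which $U\cup O$ is open.

THEOREM 3. *Let $\mu,\mu'\in\mathcal M$. Then $\nu_\mu$ is stochastically smaller than $\nu_{\mu'}$ if and only if $\mu(U)\le\mu'(U)$ for all quasi-open $U$. In particular, $\nu_\mu=\nu_{\mu'}$ if and only if $\mu$ and $\mu'$ agree on quasi-open sets.*

Theorems 1–3 together classify $\mathcal I$. Our last result treats the spherically symmetric measures, meaning those preserved by all automorphisms that fix $o$. It also identifies the one-type limits of the kind studied in [3] and [1]. Let $\sigma$ be the uniform probability measure on $\partial\mathbb T$, and let $\infty\sigma=\sigma+\sigma+\cdots$.

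THEOREM 4. (i) *We have $I(\sigma)<\infty$. The spherically symmetric members of $\mathcal I_e$ are the distinct measures $\nu_{a\sigma}$, $0\le a\le\infty$, and $\nu_{\infty\sigma}=\bar\nu$.*

(ii) *If $\eta=S(y_1)\cup\dots\cup S(y_k)$, then $\zeta^\eta_t\Rightarrow\nu_\mu$, where $\mu$ is the restriction of $\infty\sigma$ to $[y_1]\cup\dots\cup[y_k]$.*

Theorems 1 and 2 also show that the one-type limit assumed to exist in Theorem 4 of [1] must be some $\nu_\mu$. We do not classify the invariant measures of the two-type process.

The form of the answer is modeled on the classification of positive solutions of $\Delta u=u^2$ by their fine trace, due to Dynkin and Kuznetsov [4] and Mselati [16]. That theory rests on a branching property and a closed equation, and the contact process has neither. Lemma 8 below is a relative of Lyons' capacity theorem for percolation on trees [14]. Identifying measures that agree on quasi-open sets is familiar from the theory of capacitary measures [2].

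Section 2 contains the graphical construction, and Section 3 two properties of the weak survival phase. Theorems 1–4 are proved in Sections 4–7.

**2. Construction and duality.** Put death marks on each site at rate 1, and arrows on each directed edge at rate $\lambda$, using independent Poisson processes. Let $\mathcal F_t$ be generated by these up to time $t$. A path moves forward in time, may follow arrows, and avoids death marks. Let $\zeta^{A,s}_t$ be the set of $z$ such that a path leads from $A\times\{s\}$ to $(z,t)$, and let $\zeta^A=\zeta^{A,0}$. Then $\zeta^{A\cup B}=\zeta^A\cup\zeta^B$. Reversing time gives the duality equation
$$P(\zeta^\eta_t\cap A=\varnothing)=P(\zeta^A_t\cap\eta=\varnothing).\tag{2.1}$$
Thus $\nu\in\mathcal I$ if and only if $q_\nu(A)=Eq_\nu(\zeta^A_t)$ for all $A$ and $t$.

Throughout, $c$ and $C$ are positive constants that depend only on $d$ and $\lambda$, while $C_A$ may also depend on $A$. We write $f\asymp f'$ if $cf'\le f\le Cf'$, and put $\mathbb B_n=\{x:|x|<n\}$.

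LEMMA 1. *On an enlarged space there is a contact process $\tilde\zeta$ started from $A$ and independent of $\zeta^B$ such that $\zeta^A_t\subset\zeta^B_t\cup\tilde\zeta_t$ for all $t$. It equals $\zeta^A$ up to and including the first time that $\zeta^A_t\cap\zeta^B_t\ne\varnothing$.*

PROOF. Take a second, independent graphical construction. At time $t$, let $\tilde\zeta$ read the death marks at $x$ and the arrows out of $x$ from the second construction if $x\in\zeta^B_{t-}$, and from the original one otherwise. No mark or arrow is used by both $\tilde\zeta$ and $\zeta^B$, so the pair has the transition rates of two independent contact processes. Every transition preserves the stated inclusion. Until $\zeta^A$ and $\zeta^B$ meet, $\tilde\zeta$ uses only the original construction. $\square$

In particular, $m(A,B)$ is also the probability that $\zeta^A$ and $\zeta^B$ meet. For $[0,1]$-valued functions $F,F'$ of trajectories we get
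$$|E[F(\zeta^A)F'(\zeta^B)]-EF(\zeta^A)\,EF'(\zeta^B)|\le m(A,B).\tag{2.2}$$

For $y\ne o$, let $\bar y$ be the parent of $y$. Let $\hat\zeta^{y,s}$ be the process started from $(y,s)$ that uses only paths inside $S(y)$, and let $\hat g(k)\le g(k)$ be its expected occupation time of a site of $S(y)$ at distance $k$ from $y$. Suppose $A\cap S(y)=\varnothing$. An *entry* into $S(y)$ is a time $s$ at which $\bar y\in\zeta^A_s$ and there is an arrow from $\bar y$ to $y$. Cutting each path at its last entry gives
$$\zeta^A_t\cap S(y)=\bigcup_{\text{entries }s\le t}\hat\zeta^{y,s}_t.\tag{2.3}$$
Let $N_t(y)$ be the number of entries up to time $t$. Then $EN_\infty(y)=\lambda G(A,\bar y)$. So (2.3) and the strong Markov property imply
$$g(j+k+1)\le\lambda g(j)\hat g(k).\tag{2.4}$$

Let $x\ne o$ have distinct children $x_1,x_2$. We say that $\zeta^o$ *forks* at $x$ if it reaches $x$ and, before the next death mark at $x$, there are arrows from $x$ to both $x_1$ and $x_2$. This has probability at least $cu(|x|)$. Given a fork and the times $s_1,s_2$ of the first such arrows, the processes $\hat\zeta^{x_i,s_i}\subset\zeta^o$ are independent, and are copies of $\hat\zeta^{x_i,0}$ shifted in time.

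LEMMA 2. *Let $a\ge0$ be a finitely supported function on $\mathbb T$, let $T\le\infty$, and put $Y^A=\int_0^T\sum_{z\in\zeta^A_t}a(z)\,dt$. Suppose that $EY^x\le H(x)<\infty$ for all $x$, and that $H(x')\le H(x)/\beta$ for neighbors $x,x'$. Then for $0\le s<T$,*
$$E\big(Y^A-E[Y^A\mid\mathcal F_s]\big)^2\le C\sum_xH(x)^2\int_s^TP(x\in\zeta^A_t)\,dt.$$

PROOF. By Fatou's lemma we may take $T<\infty$. The martingale $E[Y^A\mid\mathcal F_t]$ is bounded and has finite variation, so the left side is the expected sum of its squared jumps after time $s$. Since $\zeta^{B\cup\{x\}}=\zeta^B\cup\zeta^x$, a birth or death at $x$ causes a jump of size at most $H(x)$. An occupied site dies at rate 1 and causes births at its neighbors at total rate at most $\lambda(d+1)$. $\square$

We will often use Lemma 2 together with the bound
$$\sum_{x}\beta^{|x-z_1|+|x-z_2|+|x-z_3|}\le C\beta^{(|z_1-z_2|+|z_2-z_3|+|z_3-z_1|)/2}.\tag{2.5}$$
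To check it, suppose that $x$ is at distance $j$ from the subtree spanned by $z_1,z_2,z_3$, and that the nearest point of this subtree is at distance $k$ from their median. There are at most $6d^j$ such $x$. For each of them the exponent on the left exceeds the one on the right by $3j+k$. Finally, $d\beta^3<1$ by (1.2).

**3. Two properties of the weak survival phase.** Estimates related to the first proposition appear in [18] and, for percolation, in [6]. We need a version with no polynomial corrections that is valid at $\lambda^*$, so we give a proof.

PROPOSITION 1. *We have $u(n)\asymp g(n)\asymp\hat g(n)\asymp\beta^n$, and $E[L^x(z)^2]\le C\beta^{|x-z|}$.*

PROOF. Let $|x-z|=n$. We first show that
$$P(L^x(z)>r)\le C\beta^nr^{-3/4},\qquad r>0.\tag{3.1}$$
Choose $k_0$ and $t_0$ so that, with $b=\beta^{k_0}$, a given site at distance $k_0$ is reached within time $t_0$ with probability at least $b^{5/4}$. For $j\ge1$ pick a site $z_j$ at distance $jk_0$ from $z$ and $n+jk_0$ from $x$. From any stopping time at which $z$ is occupied, $z_j$ is reached within time $jt_0$ with conditional probability at least $b^{5j/4}$. Make one such attempt when $z$ is first occupied, and each later one at the first occupation of $z$ at least $jt_0$ after the previous attempt began. If $L^x(z)>r$, there are at least $r/(jt_0)$ attempts. Hence
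$$P(L^x(z)>r)\le u(n+jk_0)+u(n)\exp\big(-rb^{5j/4}/(jt_0)\big).$$
For $r=b^{-4j/3}$ the right side is at most $C\beta^nb^j$. Monotonicity in $r$ and (1.2) now give (3.1).

Let $L_T$ be the part of $L^x(z)$ accumulated by a finite time $T$, and put $\chi=1\vee\sup_n\beta^{-n}EL_T$. By (1.2), $\chi\le1\vee T$. Lemma 2 with $H(\cdot)=\chi\beta^{|\cdot-z|}$, and (2.5), give
$$EL_T^2\le C\chi^3\beta^n.$$
Now use $L_T\le(L_T\wedge r)+L_T^2/r$ with $r=\chi^3$. By (3.1) we obtain $\chi\le C\chi^{3/4}$. So $\chi$ is bounded uniformly in $T$, which proves all the upper bounds.

By (2.4) the sequence $\lambda g(n-1)$ is submultiplicative. Since $g\ge u$, Fekete's lemma gives $\lambda g(n-1)\ge\beta^n$. The lower bound for $\hat g$ follows from (2.4) with $j=0$. Finally, $u(n)\ge g(n)^2/E[L^x(z)^2]$. $\square$

In particular, every sector has finitely many entries, and every site is eventually vacant in $\zeta^A$. The *limit set* $\Lambda(w)$ of a trajectory $w$ is the set of rays $\gamma$ such that $w$ visits every $S(\gamma_n)$.

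PROPOSITION 2. *For two independent contact processes started from finite sets, almost surely only finitely many sectors are visited by both.*

PROOF. By König's lemma we must show that their limit sets $\Lambda,\Lambda'$ are disjoint. Let $\kappa$ be the probability that two independent copies of $\hat\zeta^{y,0}$ have intersecting limit sets. It does not depend on $y\ne o$. By (2.3) it suffices to show that $\kappa=0$.

Start both processes from $o$. Let $X_n$ count the sites $x$ with $|x|=n$ for which $[x]$ meets $\Lambda\cap\Lambda'$, and put $e_n=(d+1)d^{n-1}u(n)^2$ for $n\ge1$. Then $EX_n\le e_n\le2$ by (1.2). Every counted site has a counted child. If both processes fork at $x$, then with conditional probability at least $\kappa^2$ two children of $x$ are counted. Therefore
$$EX_{n+1}-EX_n\ge c\kappa^2e_n\ge c\kappa^2EX_n.$$
If $\kappa>0$, this makes $EX_n$ positive for $n\geq2$ and then unbounded, a contradiction. $\square$

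Call a random trajectory $w$ *free* if almost surely it visits finitely many sites in each bounded time interval, and $w_t=\zeta^{w_k,k}_t$ for some random integer $k$ and all $t\ge k$. The processes $\zeta^{A,s}$ are free, and so are finite unions of free trajectories. Since $y$ is eventually vacant, $w\cap S(y)$ is free when $w$ is. For the same reason $\hat\zeta^{y,s}$ is free, also when $s$ is a stopping time.

LEMMA 3. *Let $w$ and $w'$ be free. Almost surely the following holds for all but finitely many $y$. If both $w$ and $w'$ visit $S(y)$, then $w_t\cap S(y)=w'_t\cap S(y)$ for all $t$.*

PROOF. There are countably many triples $(A,B,k)$, so it is enough to treat $w=\zeta^A$ and $w'=\zeta^B$. Take $\tilde\zeta$ from Lemma 1. By Proposition 2, with finitely many exceptions, a sector visited by $\zeta^B$ is not visited by $\tilde\zeta$. In such a sector $\zeta^A_t\subset\zeta^B_t$ for all $t$. Now exchange $A$ and $B$. $\square$

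**4. Proof of Theorem 1.** A *functional* is a family $Z=(Z(A,s))$ of $[0,\infty]$-valued random variables, indexed by finite $A$ and $s\ge0$, with the following properties. Each is required almost surely, for fixed $A,B$ and $s\le t$.

(Z1) $Z(A,s)$ is a measurable function of the trajectory $\zeta^{A,s}$, and $Z(\varnothing,s)=0$.

(Z2) $Z(A,s)=Z(\zeta^{A,s}_t,t)$.

(Z3) $Z(A\cup B,s)=Z(A,s)+Z(B,s)$ on the event that $\zeta^{A,s}$ and $\zeta^{B,s}$ never meet.

Relations between functionals are meant almost surely for each $(A,s)$. For free $w$, (Z2) shows that $Z(w_k,k)$ is constant for large integers $k$. We call this value $Z(w)$, and put $Z(w;y)=Z(w\cap S(y))$. Applying (Z3) after $w$ has left $\mathbb B_{n+1}$ for good gives
$$Z(w)=\sum_{|y|=n}Z(w;y).\tag{4.1}$$
Let $w$ be the union of finitely many free trajectories $w^i$. By Lemma 3, for all large $n$ and every set $J$ of indices,
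$$Z\Big(\bigcup_{i\in J}w^i\Big)=\sum_{|y|=n}Z(w;y)\,1\{\text{some }w^i,\ i\in J,\text{ visits }S(y)\}.\tag{4.2}$$
Thus $Z$ is monotone and subadditive on free trajectories.

Put $q(A,s)=q^Z(A,s)=Ee^{-Z(A,s)}$. By (Z1), (Z2) and martingale convergence,
$$q(A,s)=Eq(\zeta^{A,s}_t,t),\qquad s\le t,\tag{4.3}$$
$$e^{-Z(w)}=\lim_{k\to\infty}q(w_k,k).\tag{4.4}$$
In particular, $q^Z$ determines $Z$.

LEMMA 4. *A $[0,1]$-valued function $q$ with $q(\varnothing,s)=1$ equals $q^Z$ for some functional $Z$ if and only if (4.3) holds and each $q(\cdot,s)$ satisfies (1.1). In that case $q(\cdot,s)=q_{\nu_s}$ for some probability measures $\nu_s$.*

PROOF. Let $q=q^Z$ and use the coupling of Lemma 1 from time $s$. Outside an event of probability $m(A,B)$, $Z(A\cup B,s)$ is the sum of $Z(B,s)$ and an independent copy of $Z(A,s)$. This gives (1.1).

Conversely, given $q$, define $e^{-Z(A,s)}$ as the limit of the martingale $q(\zeta^{A,s}_k,k)$. Then $q^Z=q$, and (Z1) and (Z2) hold. If $D$ is the event in (Z3), then
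$$m(\zeta^{A,s}_k,\zeta^{B,s}_k)\le P(D^c\mid\mathcal F_k)\to0\qquad\text{on }D.$$
So (1.1) gives (Z3).

For the last claim, fix $B$ and apply (4.2) to the trajectories $\zeta^{x,s}$, $x\in B$. Given the graphical construction, mark each sector $S(y)$, $|y|=n$, independently with probability $1-e^{-Z(w;y)}$. Let $\eta$ be the set of $x\in B$ for which $\zeta^{x,s}$ visits a marked sector. Then $P(\eta\cap A=\varnothing)=q(A,s)$ for all $A\subset B$. These laws are consistent in $B$ and define $\nu_s$. $\square$

Write $Z(A,s)=\Phi_{A,s}(\zeta^{A,s}_{s+\cdot})$. For $r\ge0$ define the time shift by
$$\Theta_rZ(A,s)=\Phi_{A,s+r}(\zeta^{A,s}_{s+\cdot}).$$
Then $\Theta_rZ$ is a functional, it depends linearly on $Z$, and $q^{\Theta_rZ}(A,s)=q^Z(A,s+r)$. We call $Z$ *stationary* if $\Theta_rZ=Z$ for all $r$. Equivalently, $q^Z(A,s)=q^Z(A)$ does not depend on $s$. In this case $e^{-Z(w)}=\lim_{t\to\infty}q^Z(w_t)$, so the law of $Z(w)$ depends only on the law of $w$ up to time shifts.

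Let $\mathcal I_0$ be the compact set of $\nu\in\mathcal I$ that satisfy (1.1). By Lemma 4,
$$q_\nu=q^Z\ \text{ is a bijection between }\mathcal I_0\text{ and the stationary functionals.}\tag{4.5}$$

The next lemma will exclude oscillations in time. Its use of a Harnack inequality in time is suggested by the argument of Korányi and Taylor [7] for the heat equation.

LEMMA 5. *Every functional satisfies $\Theta_rZ\le e^rZ$. If moreover $\{\Theta_rZ=\infty\}=\{Z=\infty\}$, then on $\{Z(A,s)<\infty\}$ the sequence $\Theta_{jr}Z(A,s)$, $j\ge0$, is finite and convex.*

PROOF. By (4.3) and duality, $\nu_s$ is the law at time $r$ of the process started from $\nu_{s+r}$. A particle lives for time $r$ with probability $e^{-r}$, so
$$1-q(A,s)\ge e^{-r}(1-q(A,s+r)).$$
By (4.4), $1-e^{-\Theta_rZ}\le e^r(1-e^{-Z})\le e^rZ$. Apply this to $\varepsilon Z$, divide by $\varepsilon$, and let $\varepsilon\to0$. This proves the first claim.

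Let $Q=e^{-r}\Theta_r$, and let $\mathcal C$ be the class of functionals $W$ with $\{W=\infty\}=\{Z=\infty\}$. Under the extra hypothesis, $Q$ maps $\mathcal C$ into itself. So does $W\mapsto W-QW$, if we set $\infty-\infty=\infty$. Indeed, the difference is nonnegative by the first claim. It satisfies (Z3) because there either all three terms are finite or both sides are infinite.

It follows that $(1-Q)^iQ^jZ\ge0$ for all $i,j\ge0$. On $\{Z(A,s)<\infty\}$, then, the sequence $Q^jZ(A,s)$ is finite and completely monotone. By Hausdorff's moment theorem it is a mixture of sequences $\rho^j$ with $0\le\rho\le1$. So $\Theta_{jr}Z(A,s)$ is a mixture of the convex sequences $(e^r\rho)^j$. $\square$

PROOF OF THEOREM 1. We first show that every $\nu\in\mathcal I$ is a mixture of members of $\mathcal I_0$. Let $\boldsymbol\eta=(\eta_t)_{t\in\mathbb R}$ be a stationary contact process with marginal $\nu$, independent of our graphical construction. Put $\mathcal T=\bigcap_t\sigma(\eta_s:s\le t)$. By (2.1) and backward martingale convergence, for each $A$ and $s$, almost surely
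$$q^{\boldsymbol\eta}(A,s):=\lim_{k\to\infty}P(\zeta^{A,s}_k\cap\eta_{-k}=\varnothing\mid\boldsymbol\eta)=P(\eta_{-s}\cap A=\varnothing\mid\mathcal T).\tag{4.6}$$
For almost every $\boldsymbol\eta$ the limit exists for all $A$ and all integers $s$. By the Markov property it then exists for all $s$ and satisfies (4.3). It satisfies (1.1) by (2.2). Let $Z^{\boldsymbol\eta}$ be the corresponding functional.

Fix $r>0$, $A$ and $s$, and put
$$X_j=\Theta_{jr}Z^{\boldsymbol\eta}(A,s)=-\log\lim_kq^{\boldsymbol\eta}(\zeta^{A,s}_k,k+jr).$$
By the last expression in (4.6), the law of $q^{\boldsymbol\eta}$ is invariant under time shifts. Hence $(X_j)$ is a stationary sequence under the joint law of $\boldsymbol\eta$ and $\zeta$. Lemma 5 gives $\{X_1=\infty\}\subset\{X_0=\infty\}$, and these events have equal probability. Using this for all $A$ and integers $s$, and then (Z2), we see that $Z^{\boldsymbol\eta}$ satisfies the extra hypothesis of Lemma 5 for almost every $\boldsymbol\eta$.

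On the invariant event $\{X_0<\infty\}$, the increments $X_{j+1}-X_j$ are therefore stationary and nondecreasing, so they are all equal. They vanish because the law of $X_j$ does not depend on $j$. Thus, almost surely, $q^{\boldsymbol\eta}(\cdot,r)=q^{\boldsymbol\eta}(\cdot,0)$ for all rational $r$. By (4.3) and right continuity of $\zeta^A$, the function $q^{\boldsymbol\eta}(\cdot,0)$ belongs to a measure $\nu^{\boldsymbol\eta}\in\mathcal I_0$. By (4.6), $\nu=E\nu^{\boldsymbol\eta}$.

Next we prove uniqueness, by a factorization argument like the one used for the voter model in Chapter V of [10]. Suppose $\nu=\int\nu'\,\pi(d\nu')$ with $\pi$ a probability measure on $\mathcal I_0$. Let $\zeta^1,\dots,\zeta^k$ be independent contact processes started from $A_1,\dots,A_k$. Since $m(\cdot,B)$ is subadditive, iterating (1.1) gives, for $\nu'\in\mathcal I_0$,
$$\Big|Eq_{\nu'}\Big(\bigcup_i\zeta^i_t\Big)-\prod_iq_{\nu'}(A_i)\Big|\le\sum_{i<j}Em(\zeta^i_t,\zeta^j_t).$$
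Each term on the right is the probability that $\zeta^i$ and $\zeta^j$ meet at or after time $t$. It tends to 0 by Proposition 2, because every site is eventually vacant. Hence
$$\int\prod_iq_{\nu'}(A_i)\,\pi(d\nu')=\lim_{t\to\infty}Eq_\nu\Big(\bigcup_i\zeta^i_t\Big).$$
By the Stone–Weierstrass theorem, $\nu$ determines $\pi$.

Existence of the mixture gives $\mathcal I_e\subset\mathcal I_0$. Conversely, suppose $\nu\in\mathcal I_0$ is the average of two invariant measures. Their mixing measures must average to the point mass at $\nu$, so both measures equal $\nu$. This proves (i) and (ii). In (iii), the limit is invariant by the Feller property, and it satisfies (1.1) by (2.1) and (2.2). $\square$

**5. Proof of Theorem 2.** By (4.5) and Theorem 1, our task is to identify the stationary functionals. We first construct $Z_\mu$ as a weak limit, without yet knowing that (1.3) converges. Given a stationary $Z$, we then find a $Z_\mu\le Z$ that accounts for a fixed fraction of $Z$ as seen from any prescribed initial set. Subtracting and repeating exhausts $Z$. The convergence of (1.3) is deduced at the end from the classification.

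For a finite measure $\mu$, put
$$H_\mu(x)=\int\lim_n\beta^{|x-\gamma_n|-n}\,\mu(d\gamma).$$
The sequence in the integrand is nondecreasing and eventually constant. So Proposition 1 gives $EZ_{\mu,n}(\zeta^x)\le CH_\mu(x)$. If $\mu$ is carried by $[y]$, then (2.5) applied to $y,\gamma_n,\gamma'_n$ gives the second part of
$$H_\mu(y)=\beta^{-|y|}\|\mu\|,\qquad\sum_x\beta^{|x-y|}H_\mu(x)^2\le C\beta^{-|y|}I(\mu).\tag{5.1}$$
Now let $I(\mu)<\infty$. By Lemma 2 and (5.1) with $y=o$,
$$E\big(Z_{\mu,n}(\zeta^A)-E[Z_{\mu,n}(\zeta^A)\mid\mathcal F_s]\big)^2\le C\sum_xH_\mu(x)^2\int_s^\infty P(x\in\zeta^A_t)\,dt\le C_AI(\mu).\tag{5.2}$$
As $\|\mu\|^2\le I(\mu)$, we get $E[Z_{\mu,n}(\zeta^A)^2]\le C_AI(\mu)$.

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. Until further notice, $Z_\mu(A,s)$ denotes the weak $L^2$ limit of $Z_{\mu,n}(\zeta^{A,s})$ along $\mathcal U$. It is a function of $\zeta^{A,s}_{s+\cdot}$, and this function does not depend on $s$. If two $L^2$-bounded sequences eventually agree on some event, then their weak limits agree on that event. This gives (Z2) and (Z3), so $Z_\mu$ is a stationary functional. It also shows that $Z_\mu(w)$ is the weak limit of $Z_{\mu,n}(w)$ for every free $w\subset\zeta^A$.

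The map $\mu\mapsto Z_\mu$ is additive and positively homogeneous, hence increasing. Moreover,
$$EZ_\mu(\zeta^o;y)=\mu(y),\qquad EZ_\mu(\zeta^A)=\int K(A,\gamma)\,\mu(d\gamma),\tag{5.3}$$
where $K(A,\gamma)=\lim_{\mathcal U}G(A,\gamma_n)/g(n)\le C_A$. If $A\subset\mathbb B_j$, then by symmetry $K(A,\gamma)$ depends on $\gamma$ only through $\gamma_j$.

For $\mu=\sum\mu_k\in\mathcal M$, put $Z_\mu=\sum Z_{\mu_k}$. This is a stationary functional. To see that it depends only on $\mu$, let $\theta\le\mu$ have finite energy. The measures $\theta\wedge\sum_{k\le j}\mu_k$ increase to $\theta$, so by (5.3) their functionals converge to $Z_\theta$ in $L^1$. Hence $Z_\theta\le\sum Z_{\mu_k}$. Apply this to the partial sums of any other decomposition.

We now need four lemmas. In the first, let $n\ge1$ and $A\subset\mathbb B_n$, and let $\tau\le\infty$ be a stopping time. Let $w^\tau$ be the union of the processes $\hat\zeta^{y,s}$ over all $|y|=n$ and all entries $s\le\tau$ into $S(y)$. It is free and contained in $\zeta^A$.

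LEMMA 6. *If $|y|=n$ and $z\in S(y)$, then*
$$E\int1\{z\in w^\tau_t\}\,dt\asymp EN_\tau(y)\,\beta^{|z-y|}.$$

PROOF. Put $k=|z-y|$. Let $R_t$ be the number of entries $s\le\tau\wedge t$ with $z\in\hat\zeta^{y,s}_t$. By the strong Markov property, $E\int R_t\,dt=EN_\tau(y)\hat g(k)$. This gives the upper bound.

To count pairs of entries, apply the strong Markov property at the earlier one, and allow the later one to be any arrow from $\bar y$ to $y$. These arrows are independent of the construction inside $S(y)$, so
$$E\int R_t(R_t-1)\,dt\le2\lambda EN_\tau(y)\int_0^\infty\!\!\int_0^tP(z\in\zeta^{y,0}_t\cap\zeta^{y,r}_t)\,dr\,dt.$$
By time reversal the double integral equals $\frac12E[L^z(y)^2]\le C\beta^k$. The lower bound now follows from the Cauchy–Schwarz inequality for the measure $P\otimes dt$. $\square$

In the next three lemmas $Z$ is a stationary functional. The constants do not depend on $Z$. For $y\ne o$ put
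$$v(y)=E[1-e^{-Z(\hat\zeta^{y,0})}],\qquad p(y)=E[1-e^{-Z(\zeta^o;y)}].$$
Note that $v(y)<1$. Monotonicity gives $p(y)\ge u(|y|)v(y)$. Subadditivity and (2.3) give $p(y)\le\lambda g(|y|-1)v(y)$. Thus
$$p(y)\asymp\beta^{|y|}v(y).\tag{5.4}$$

LEMMA 7. *If $I(\mu)<\infty$ and $\mu(y)\le\beta^{|y|}v(y)$ for all large $|y|$, then $cZ_\mu\le Z$.*

PROOF. Let
$$X_n(w)=\beta^{-n}\sum_{|y|=n}\mu(y)\,1\{w\text{ visits }y\}.$$
A birth or death at $x$ changes $E[X_n(\zeta^A)\mid\mathcal F_t]$ by at most $H_\mu(x)$. So the proof of Lemma 2 shows that $X_n(\zeta^A)$ is bounded in $L^2$. Let $X(A,s)$ be the weak limit of $X_n(\zeta^{A,s})$ along $\mathcal U$. As before, $X$ satisfies (Z1) and (Z2) and is invariant under time shifts. We prove that $cZ_\mu\le X\le Z$.

For the second inequality, take $n$ large, with $A\subset\mathbb B_n$. For $|y|=n$ let $s_y$ be the first entry into $S(y)$. Put
$$F_y=e^{-Z(\hat\zeta^{y,s_y})}/(1-v(y))\quad\text{if }s_y<\infty,\qquad F_y=1\quad\text{otherwise}.$$
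The bounded martingale $E[F_y\mid\mathcal F_t]$ equals 1 for $t\le s_y$, and is a fixed function of $\hat\zeta^{y,s_y}_t$ afterward. It is therefore piecewise constant, and jumps only at marks and arrows inside $S(y)$. These martingales have no common jumps, so their product is a martingale and $E\prod_yF_y=1$. By (4.1) and monotonicity, $\prod_yF_y\ge e^{X_n(\zeta^A)-Z(\zeta^A)}$.

The set $\{Y\in L^2:Ee^{Y-Z(\zeta^A)}\le1\}$ is convex, and closed by Fatou's lemma, hence weakly closed. So $Ee^{X(A,0)-Z(A,0)}\le1$ for every $A$. By (Z2) and the Markov property, $E[e^{X(A,0)-Z(A,0)}\mid\mathcal F_k]\le1$. Letting $k\to\infty$ gives $X\le Z$.

For the first inequality, fix a nonempty $A\subset\mathbb B_j$. Let $|y|=j$ and $z\in S(y)$. By Lemma 2,
$$E[L^A(z)^2]\le G(A,z)^2+C\sum_xG(A,x)\beta^{2|x-z|}.$$
By Lemma 6 with $\tau=\infty$ and (2.5), the terms with $x\in S(y)$ sum to at most $CEN_\infty(y)\beta^{|z-y|}\le CG(A,z)$. The rest of the right side is at most $C_A\beta^{2|z|}$, which is less than $G(A,z)$ for large $|z|$. Hence $P(L^A(z)>0)\ge cG(A,z)$ for large $|z|$, with $c$ independent of $A$.

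It follows that $EX(A,0)\ge cEZ_\mu(A,0)$ for every $A$. By (Z2) the same inequality holds conditionally on $\mathcal F_k$, and letting $k\to\infty$ gives $X\ge cZ_\mu$. $\square$

LEMMA 8. *For each $y\ne o$ there is a measure $\mu_y$ on $[y]$ such that*
$$\|\mu_y\|=p(y),\qquad\mu_y(x)\le p(x)\ \text{ for }x\in S(y),\qquad I(\mu_y)\le Cp(y).$$

PROOF. Let $x\in S(y)$ have children $x_1,\dots,x_d$. Put $b(x)=\sum_ip(x_i)$ and $a_i=1-e^{-Z(\zeta^o;x_i)}$. For $j\ne k$,
$$1-e^{-Z(\zeta^o;x)}=1-\prod_i(1-a_i)\le\sum_ia_i-a_ja_k.$$
By considering a fork at $x$ we get $Ea_ja_k\ge cu(|x|)v(x_j)v(x_k)$. Take expectations, average over the pairs $j\neq k$, and use (5.4) and Proposition 1. The result is
$$\beta^{-|x|}\sum_{j\ne k}p(x_j)p(x_k)\le C(b(x)-p(x)).\tag{5.5}$$

Define $\rho$ on $S(y)$ by $\rho(y)=1$ and
$$\rho(x_i)=\rho'(x):=\rho(x)p(x)/b(x),$$
with $0/0=0$. By (5.5), $\rho$ is nonincreasing along rays. The numbers $\mu_y(x)=\rho(x)p(x)$ satisfy $\sum_i\mu_y(x_i)=\mu_y(x)$. So they define a measure with the first two properties, and it has no atoms by (5.4).

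By (5.5),
$$\beta^{-|x|}\sum_{j\ne k}\mu_y(x_j)\mu_y(x_k)\le C\rho(x)\rho'(x)(b(x)-p(x))=C\mu_y(x)(\rho(x)-\rho'(x)).$$
Summing over $x\in S(y)$ gives
$$I(\mu_y)\le C\int\sum_{n\ge|y|}\big(\rho(\gamma_n)-\rho(\gamma_{n+1})\big)\,\mu_y(d\gamma)\le Cp(y).\qquad\square$$

LEMMA 9. *For each $A$ there is a measure $\mu$ of finite energy such that $Z_\mu\le Z$ and*
$$E[1-e^{-Z_\mu(\zeta^A)}]\ge cE[1-e^{-Z(\zeta^A)}].$$

PROOF. Take $n\ge1$ with $A\subset\mathbb B_n$, and let $\theta=\sum_{|y|=n}\mu_y$. It has finite energy. By (5.4) and Lemmas 7 and 8, $\varepsilon Z_\theta\le Z$ for all $\varepsilon\le c$.

Let $\tau$ be the first time $t$ at which $\sum_{|y|=n}N_t(y)v(y)\ge1$, and put $V=\sum_{|y|=n}N_\tau(y)v(y)$. Then $V\le2$. On $\{\tau=\infty\}$ we have $Z(\zeta^A)=Z(w^\tau)$. So by subadditivity,
$$E[1-e^{-Z(\zeta^A)}]\le P(\tau<\infty)+E[1-e^{-Z(w^\tau)}]\le2EV.\tag{5.6}$$

For $\ell\ge n$ put $Y=Z_{\theta,\ell}(w^\tau)$. We claim that
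$$EY\ge cEV,\qquad EY^2\le CEV.\tag{5.7}$$
The first bound follows from Lemma 6, since $\beta^{-n}\|\mu_y\|\asymp v(y)$.

For the second, note that between entries $w^\tau$ evolves as the contact process on the forest $\mathbb T\setminus\mathbb B_n$. Let $h(B)$ be the mean of $Z_{\theta,\ell}$ for the process on this forest started from $B$. Adding or removing a site $x\in S(y)$ changes $h$ by at most $CH_{\mu_y}(x)$. Let $Y_t$ be the part of $Y$ accumulated by time $t$. Let $J_t$ be the sum of the jumps of $h(w^\tau_s)$, $s\le t$, that are caused by entries. By (5.1), $0\le J_t\le CV$.

By Dynkin's formula, $M_t=Y_t+h(w^\tau_t)-J_t$ is a local martingale with $M_0=0$. As in Lemma 2, and then by Lemma 6, (5.1) and Lemma 8, its expected quadratic variation is at most
$$C\sum_{|y|=n}EN_\tau(y)\sum_{x\in S(y)}\beta^{|x-y|}H_{\mu_y}(x)^2\le C\sum_{|y|=n}EN_\tau(y)\,\beta^{-n}I(\mu_y)\le CEV.$$
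Since $0\le Y_t\le M_t+CV$ and $V^2\le2V$, the claim follows.

The bounds (5.7) pass to the weak limit $Z_\theta(w^\tau)$, which is at most $Z_\theta(\zeta^A)$. Using $1-e^{-a}\ge a-a^2/2$, we get
$$E[1-e^{-\varepsilon Z_\theta(\zeta^A)}]\ge(c\varepsilon-C\varepsilon^2)EV.$$
Take $\mu=\varepsilon\theta$ for a small constant $\varepsilon$, and compare with (5.6). $\square$

PROOF OF THEOREM 2. Let $Z$ be a stationary functional. List the finite sets as $A_1,A_2,\dots$, with each one appearing infinitely often. Put $Z^0=Z$. Given $Z^{k-1}$, let $\mu_k$ be the measure supplied by Lemma 9 for $Z^{k-1}$ and $A_k$, and put $Z^k=Z^{k-1}-Z_{\mu_k}$. Since $Z_{\mu_k}$ is finite and at most $Z^{k-1}$, this is again a stationary functional. So are
$$D=\lim_kZ^k\qquad\text{and}\qquad R_j=\sum_{k>j}Z_{\mu_k}.$$

Given $j$ and $A$, choose $k>j$ with $A_k=A$. Since $R_j\ge Z_{\mu_k}$ and $D\le Z^{k-1}$, we get $1-q^{R_j}(A)\ge c(1-q^D(A))$. The constant does not depend on $A$, so (4.4) gives
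$$1-e^{-R_j}\ge c(1-e^{-D})\qquad\text{for all }j.$$
Let $\mu=\sum_k\mu_k$. On $\{Z_\mu<\infty\}$ we have $R_j\to0$, so $D=0$ and $Z=Z_\mu$. On $\{Z_\mu=\infty\}$ equality also holds, because $Z\ge Z_\mu$. Thus the stationary functionals are exactly the $Z_\mu$ with $\mu\in\mathcal M$. With (4.5) and Theorem 1, this proves everything except the convergence in (i).

Let $I(\mu)<\infty$, and let $Z'$ be the weak limit of $Z_{\mu,n}$ along another nonprincipal ultrafilter. It is a stationary functional, so $Z'=Z_{\mu'}$ for some $\mu'\in\mathcal M$. The first identity in (5.3) holds for both ultrafilters and extends to countable sums. It gives $\mu'(y)=\mu(y)$ for all $y$, so $\mu'=\mu$.

The weak limit therefore does not depend on $\mathcal U$, and $EZ_{\mu,n}(\zeta^B)\to EZ_\mu(\zeta^B)$ for all $B$. By the Markov property, for each $s$,
$$E[Z_{\mu,n}(\zeta^A)\mid\mathcal F_s]\to E[Z_\mu(\zeta^A)\mid\mathcal F_s]\qquad\text{a.s.}$$
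The middle term of (5.2) does not depend on $n$ and tends to 0 as $s\to\infty$. Hence $Z_{\mu,n}(\zeta^A)\to Z_\mu(\zeta^A)$ in probability. $\square$

**6. Proof of Theorem 3.** If $\nu_\mu$ is stochastically smaller than $\nu_{\mu'}$, then $Z_\mu\le Z_{\mu'}$ by (4.4). The converse follows by coupling the marks in the proof of Lemma 4. So we must show that $Z_\mu\le Z_{\mu'}$ if and only if $\mu\le\mu'$ on quasi-open sets.

Write $\Lambda=\Lambda(\zeta^o)$. We first check that
$$P(\Lambda\cap O\ne\varnothing)\le C\operatorname{Cap}(O)\qquad\text{for open }O.\tag{6.1}$$
By taking increasing limits, we may assume that $O$ is a finite union of sets $[x]$. Put $Z(w)=\infty$ if $\Lambda(w)$ meets $O$, and $Z(w)=0$ otherwise. This is a stationary functional, with $p(x)=P(\Lambda\cap O\cap[x]\ne\varnothing)$. The measure $\mu_y$ of Lemma 8 is carried by $O$, so $\operatorname{Cap}(O)\ge cp(y)$. Summing over $|y|=1$ proves (6.1).

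Suppose that $Z_\mu\le Z_{\mu'}$. For $\theta$ of finite energy, (4.1) shows that $W_\theta([y])=Z_\theta(\zeta^o;y)$ defines a finite random measure carried by $\Lambda$. Its mean is $\theta$, by (5.3). Summing, we get random measures $W_\mu$ and $W_{\mu'}$ carried by $\Lambda$, with means $\mu$ and $\mu'$. Every open set is a disjoint union of sets $[y]$, so $W_\mu\le W_{\mu'}$ on open sets.

Let $U$ be quasi-open, and choose open sets $O_k$ with $U\cup O_k$ open and $\operatorname{Cap}(O_k)\to0$. By (6.1), almost surely $\Lambda$ misses some $O_k$. For that $k$,
$$W_\mu(U)=W_\mu(U\cup O_k)\le W_{\mu'}(U\cup O_k)=W_{\mu'}(U).$$
Taking expectations gives $\mu(U)\le\mu'(U)$.

Conversely, suppose that $\mu\le\mu'$ on quasi-open sets. It suffices to show that $Z_\theta\le Z_{\mu'}$ for each $\theta\le\mu$ of finite energy. Regard measures of finite energy as elements of the Hilbert space $\mathcal H$ of functions on $\mathbb T$ with norm
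$$\|\theta\|_{\mathcal H}^2=\sum_x\beta^{-|x|}\theta(x)^2.$$
For a measure this equals $\iint\sum_{k\le|\gamma\wedge\gamma'|}\beta^{-k}\,d\theta\,d\theta\asymp I(\theta)$. Write $\mu'=\sum\mu'_k$ with each $I(\mu'_k)<\infty$. Let $\mathcal K\subset\mathcal H$ be the convex set of measures dominated by some partial sum of this series.

We claim that $\theta$ is in the closure of $\mathcal K$. If not, the Hahn–Banach theorem gives a function $\phi$ with $\sum_x\beta^{|x|}\phi(x)^2<\infty$ and
$$\sum_x\phi(x)\theta(x)>\sup_{\theta'\in\mathcal K}\sum_x\phi(x)\theta'(x).\tag{6.2}$$
Put $f(\gamma)=\sum_n\phi(\gamma_n)$ where the series converges absolutely, and $f(\gamma)=0$ elsewhere. By Cauchy–Schwarz and Fubini, $\sum_x\phi(x)\theta'(x)=\int f\,d\theta'$ for every $\theta'$ of finite energy.

Choose $n_k$ with $\sum_{|x|>n_k}\beta^{|x|}\phi(x)^2\le16^{-k}$, and consider the open sets
$$O_k=\Big\{\gamma:\sum_{n>n_k}|\phi(\gamma_n)|>2^{-k}\Big\}.$$
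By the Markov and Cauchy–Schwarz inequalities, $\theta'(O_k)\le2^{-k}\|\theta'\|_{\mathcal H}$ for every $\theta'$ of finite energy. Hence $O=\bigcup_{k>j}O_k$ has capacity at most $C4^{-j}$. The series for $f$ converges uniformly off $O$, so $\{f>a\}\cup O$ is open for every $a$. Thus the sets $\{f>a\}$ are quasi-open, and
$$\int f\,d\theta\le\int_0^\infty\mu(f>a)\,da\le\int_0^\infty\mu'(f>a)\,da\le\sup_{\theta'\in\mathcal K}\int f\,d\theta'.$$
In the last step we restrict the partial sums of $\mu'$ to $\{f>0\}$. This contradicts (6.2) and proves the claim.

Now take $\theta_i\in\mathcal K$ with $\theta_i\to\theta$ in $\mathcal H$. The variables $Z_{\theta_i}(\zeta^A)$ are bounded in $L^2$. By (5.3), their conditional expectations given $\mathcal F_s$ are $\int K(\zeta^A_s,\gamma)\,\theta_i(d\gamma)$. Since $K(B,\cdot)$ is locally constant, these converge almost surely to $E[Z_\theta(\zeta^A)\mid\mathcal F_s]$. Therefore $Z_{\theta_i}(\zeta^A)\to Z_\theta(\zeta^A)$ weakly in $L^2$. As $Z_{\theta_i}\le Z_{\mu'}$ for each $i$, we conclude that $Z_\theta\le Z_{\mu'}$. $\square$

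**7. Proof of Theorem 4.** The measure $\bar\nu$ is extremal by Theorem 1(iii), and it differs from $\delta_\varnothing$ because $\lambda>\lambda_*$. So by Theorem 2 there is a probability measure $\theta$ of finite energy. The Cauchy–Schwarz inequality on each level of the tree gives $\|\sigma\|_{\mathcal H}\le\|\theta\|_{\mathcal H}$. Hence $I(\sigma)<\infty$.

If $\psi$ is an automorphism fixing $o$, then by (1.3) the image of $\nu_\mu$ under $\psi$ is $\nu_{\mu\circ\psi^{-1}}$. So each $\nu_{a\sigma}$ is spherically symmetric. By Theorem 3 these measures are distinct and increase with $a$.

Conversely, suppose that $\nu_\mu$ is spherically symmetric. By Theorem 3, $\mu(U)=\mu(\psi^{-1}U)$ for every quasi-open $U$. The automorphisms fixing $o$ form a compact group that acts transitively on $\partial\mathbb T$. Averaging over its Haar measure gives $\mu(U)=\|\mu\|\sigma(U)$, where $\infty\cdot0=0$. So $\nu_\mu=\nu_{\|\mu\|\sigma}$. This applies to $\bar\nu$, which is the largest invariant measure and must therefore be $\nu_{\infty\sigma}$. This proves (i).

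By duality, $q_{\bar\nu}(A)$ is the probability that $\zeta^A$ dies out. So by (4.5), $Z_{\infty\sigma}(w)$ is 0 if $w$ dies out and $\infty$ otherwise. Let $\eta$ and $\mu$ be as in (ii). The trajectory $w=\zeta^A\cap\eta$ is free, so it is either eventually empty or eventually nonempty. By (1.3), $Z_\mu(\zeta^A)=Z_{\infty\sigma}(w)$. Hence, by (2.1),
$$P(\zeta^\eta_t\cap A=\varnothing)=P(w_t=\varnothing)\to Ee^{-Z_\mu(\zeta^A)},$$
which proves (ii). $\square$
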